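# Distances between conjugates: a two-sided Roth theorem and new extremal examples

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that distinct conjugates of an element α of a fixed number field are at distance at least $cM(\alpha)^{-3-\varepsilon}$, whatever the degree $r$. The best previous exponent was $\frac{41}{42}(r-1)$. We determine the order of magnitude of Evertse's cluster exponents $\kappa(\Sigma)$ for all fields, and their asymptotic value for fields with doubly transitive Galois group. When the field varies, we show that the separation exponent for algebraic numbers of degree $r$ is at least $(2r-1)/3$. Earlier lower bounds were $r/2+O(1)$. In degree 4 we obtain $5/2$, which is the exact value if Hall's conjecture holds.

## 1. Introduction

Let α be algebraic of degree $r$, with conjugates $\alpha^{(1)},\dots,\alpha^{(r)}$ and Mahler measure $M(\alpha)$. Let $\Sigma\subset\{1,\dots,r\}$ have $s\ge2$ elements. By Mahler [15], the inequality
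$$\prod_{\{i,j\}\subset\Sigma}|\alpha^{(i)}-\alpha^{(j)}|\ \ge\ c\,M(\alpha)^{-\kappa}\tag{1}$$
holds with $\kappa=r-1$ and $c=c(r)>0$. Evertse [12] studied the true exponent in two settings.

* **Fixed field.** Fix a number field $K$ of degree $r$ and number its embeddings. Then $\kappa(\Sigma)$ is the infimum of the κ such that (1) holds, with some $c>0$, for all generators α of $K$.
* **Varying field.** The number $\kappa(r)$, also written $e_{\rm irr}(r)$, is the infimum of the κ such that (1) holds, with some $c>0$, for $s=2$ and all α of degree $r$.

### Previous results

For a fixed field, Evertse [10] proved $\kappa(\Sigma)\le\frac{41}{42}(r-1)$ when $s=2$. In [12] he settled cubic fields, characterised the sets with $\kappa(\Sigma)=r-1$, and proved $\kappa(\Sigma)\le r-1-(r-s)^2/(135r)$ for the other sets. Mignotte and Payafar (see [12]) obtained $(r-1)/2$ and $(r-1)/3$ for certain pairs involving non-real embeddings, and $2$ for normal fields.

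For two numbers varying in fixed fields, Evertse [11] lowered both exponents of Liouville's inequality by a factor slightly less than 1, under hypotheses on the fields. Vojta's Roth theorem with moving targets [21] covers the case where one logarithmic height is negligible compared with the other.

For varying fields, $\kappa(3)=2$ (Evertse [12], Schönhage [18]). For $r\ge4$ the best lower bound I know of is due to Bugeaud and Dujella [3]:
$$\kappa(r)\ge \frac r2+\frac{r-2}{4(r-1)}.$$
Computations of Collins had suggested the value $r/2$ (see [12]). Larger exponents were known only for *reducible* polynomials. Bugeaud and Dujella [4] reached $(2r-1)/3$, and a family of Badziahin [1] gives $5/2$ for a linear factor times a cubic.

### New results

**Theorem 1.** *Let $E\subset\mathbb C$ be a number field and $\varepsilon>0$. There is $c>0$ such that all distinct $\alpha,\beta\in E$ satisfy*
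$$|\alpha-\beta|\ge c\,\big(M(\alpha)M(\beta)\big)^{-3-\varepsilon}.$$
*If α and β are conjugate over $\mathbb Q$, then*
$$|\alpha-\beta|\ge c\,M(\alpha)^{-3-\varepsilon}.$$
*Moreover, for $2<\mu\le3$ there is $c'=c'(E,\mu,\varepsilon)>0$ such that all distinct $\alpha,\beta\in E$ satisfy*
$$|\alpha-\beta|\ge c'M(\alpha)^{-\mu-\varepsilon}M(\beta)^{-\mu^2/(3\mu-6)-\varepsilon}.\tag{2}$$

Thus $\kappa(\{i,j\})\le3$ for every number field. Cubic fields show that 3 cannot be replaced by a number below 2. Fixing β and letting $\mu\to2$ in (2) recovers Roth's theorem.

For clusters, let $\bar\Sigma$ be the image of Σ under complex conjugation of the embeddings, and put
$$\rho=\frac{s^2}{|\Sigma\cup\bar\Sigma|}\in[s/2,\,s].$$

**Theorem 2.** *Let $K$ have degree $r\ge3$.*

*(a) For every Σ we have $\rho(1-1/s)\le\kappa(\Sigma)\le6(s-1)$.*

*(b) Suppose that the Galois group of the normal closure of $K$ is transitive on unordered pairs of embeddings, as holds for $S_r$ and $A_r$. Then*
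$$\rho-1\ \le\ \kappa(\Sigma)\ \le\ \rho+\sqrt\rho .$$

So in a fixed field the exponent is governed by the size of the cluster and not by the degree. Varying fields behave very differently.

**Theorem 3.** *For every $r\ge2$ there are infinitely many algebraic numbers α of degree $r$ having two distinct conjugates at distance $\ll_r M(\alpha)^{-(2r-1)/3}$. Hence $\kappa(r)\ge(2r-1)/3$.*

In particular, $r/2$ is not even the asymptotic value of $\kappa(r)$.

Hall's conjecture, in the weak form implied by the abc conjecture, says that $|x^3-y^2|\gg_\varepsilon|x|^{1/2-\varepsilon}$ for integers with $x^3\ne y^2$.

**Theorem 4.** *Unconditionally, $\kappa(4)\ge5/2$. If Hall's conjecture holds, then $\kappa(4)=5/2$.*

The previous lower bound was $13/6$.

The constants in Theorem 1, and those behind the upper bounds of Theorem 2, are ineffective. Those upper bounds do not supersede [12] when $s$ is close to $r$. We do not decide whether 3 can be lowered to 2, and we do not improve Mahler's bound $\kappa(r)\le r-1$ unconditionally.

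### Method

The upper bounds apply the Subspace Theorem to bases adapted to filtrations, following Faltings–Wüstholz [14], Evertse–Ferretti [13], Corvaja–Zannier [8] and Ru–Vojta [16]. We treat all conjugates as coordinates of one point of $(\mathbb P^1)^r$. The essential step is to obtain dimension estimates valid on every subvariety that could contain the points, so that no exceptional set remains.

Theorem 3 comes from a function-field version of the cubic construction in [12, 18], followed by an exchange of variable and parameter. The use of Pell equations in Theorems 3 and 4 is modelled on Danilov [9].

## 2. The Subspace Theorem along a generic sequence

In §§2–5, $E\subset\mathbb C$ is a finite Galois extension of $\mathbb Q$ with group $G$, and $\operatorname{Av}_\sigma$ is the average over $\sigma\in G$. We write $h$ for the absolute logarithmic Weil height, so that $\log M(\alpha)=\deg(\alpha)\,h(\alpha)$. For complex numbers $z\ne z'$ put
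$$\langle z\rangle=\max(1,|z|),\qquad \lambda(z,z')=\max(0,-\log|z-z'|).$$

**Subspace Theorem** ([2, Theorem 7.2.2]). *For each $\sigma\in G$ let $L_{\sigma1},\dots,L_{\sigma d}$ be independent linear forms on $E^d$, and let $\varepsilon>0$. All $y\in E^d$ outside a finite union of proper subspaces satisfy*
$$\operatorname{Av}_\sigma\sum_{k=1}^d\log\frac{\|\sigma y\|_\infty}{|\sigma(L_{\sigma k}(y))|}\le(d+\varepsilon)h(y),$$
*where $h(y)$ is the projective height.*

The usual statement has one system of forms for each archimedean place. When two embeddings define the same place, bound the mean of their two terms by the larger one. This reduces the statement above to finitely many instances of the usual one.

Call an infinite sequence in $E^n$ *generic* if each $f\in E[X_1,\dots,X_n]$ vanishes either at all but finitely many terms or at only finitely many. Since there are countably many polynomials, a diagonal argument shows that every sequence has a generic subsequence. For a generic sequence, the polynomials of the first kind form a prime ideal $\mathfrak p$.

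For $a\in\mathbb Z_{\ge0}^n$, let $V_a$ be the space of polynomials with $\deg_{X_i}\le a_i$ for all $i$. Let $W_a$ be its image in the domain $E[X_1,\dots,X_n]/\mathfrak p$. For $f\in V_a$ put
$$\|f(x)\|_\sigma=|\sigma(f(x))|\Big/\prod_i\langle\sigma x_i\rangle^{a_i}.$$

**Lemma 5.** *Let $W\subset W_a$ be a subspace of dimension $d\ge1$. For each σ, let $f_{\sigma1},\dots,f_{\sigma d}\in V_a$ represent a basis of $W$. For every $\varepsilon>0$, all but finitely many terms $x$ of the sequence satisfy*
$$\operatorname{Av}_\sigma\frac1d\sum_{k=1}^d-\log\|f_{\sigma k}(x)\|_\sigma\le(1+\varepsilon)\sum_ia_ih(x_i)+O(1).$$

*Proof.* Let $f_1,\dots,f_d\in V_a$ represent one basis of $W$, and put $y=(f_1(x),\dots,f_d(x))$. For almost all terms we have $f_{\sigma k}(x)=L_{\sigma k}(y)$, with fixed independent forms $L_{\sigma k}$. By genericity, $y$ lies in a given proper subspace only finitely often. So the Subspace Theorem applies to almost all terms.

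Put
$$A=\sum_ia_ih(x_i),\qquad B=\operatorname{Av}_\sigma\log\frac{\prod_i\langle\sigma x_i\rangle^{a_i}}{\|\sigma y\|_\infty}.$$
The triangle inequality gives $B\ge-O(1)$. The ultrametric inequality at the finite places gives $h(y)\le A-B+O(1)$. Hence the left side in the lemma is at most
$$B+(1+\varepsilon)h(y)\le(1+\varepsilon)A+O(1).\qquad\square$$

## 3. Pairs: proof of Theorem 1

For $u,v>0$ define
$$b(u,v)=\int_0^{\min(u,v)}\Big(1-\frac tu\Big)\Big(1-\frac tv\Big)\,dt.$$
Then $b(1,w)=\frac12-\frac1{6w}$ for $w\ge1$. In particular $b(1,1)=\frac13$.

**Proposition 6.** *Fix $w_1,\dots,w_n>0$ and $\varepsilon>0$. For all $x\in E^n$,*
$$\operatorname{Av}_\sigma\ \max_{i,j:\ x_i\ne x_j}b(w_i,w_j)\,\lambda(\sigma x_i,\sigma x_j)\le(1+\varepsilon)\sum_iw_ih(x_i)+O(1).$$
*An empty maximum is $0$, and the constant depends only on $E$, $w$ and ε.*

*Proof.* Suppose not. Then along some sequence the left side minus $(1+\varepsilon)\sum w_ih(x_i)$ tends to $+\infty$. Pass to a generic subsequence along which, for each σ, the maximum is attained at a fixed pair $(i_\sigma,j_\sigma)$. Then $X_{i_\sigma}-X_{j_\sigma}\notin\mathfrak p$.

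Let $e_i$ be the $i$-th unit vector. We claim that for every $a$,
$$\dim W_{a-ke_i}\ge\Big(1-\frac k{a_i+1}\Big)\dim W_a\qquad(0\le k\le a_i).\tag{3}$$
Let $U_m$ be the space $W_a$ with $a_i$ replaced by $m$, and let $U_{-1}=0$. Then $U_m=U_0+X_iU_0+\dots+X_i^mU_0$. Multiplication by $X_i$ therefore maps $U_m/U_{m-1}$ onto $U_{m+1}/U_m$. So the dimensions of these quotients are non-increasing, and so is their running mean $\dim U_m/(m+1)$. This proves (3).

Take $a_i=\lfloor Nw_i\rfloor$ with $N$ large, and let $d=\dim W_a$. Fix σ and write $(i,j)=(i_\sigma,j_\sigma)$. The spaces
$$W^k=(X_i-X_j)^k\,W_{a-ke_i-ke_j}\qquad(0\le k\le\min(a_i,a_j))$$
form a decreasing filtration of $W_a$. Multiplication by $X_i-X_j$ is injective modulo $\mathfrak p$. Two applications of (3) give
$$\frac1d\sum_{k\ge1}\dim W^k\ \ge\ b_{\sigma,N}:=\sum_{k=1}^{\min(a_i,a_j)}\Big(1-\frac k{a_i+1}\Big)\Big(1-\frac k{a_j+1}\Big).$$

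Choose a basis of $W_a$ adapted to this filtration. Its elements are represented by polynomials $f=(X_i-X_j)^kg$ with $g\in V_{a-ke_i-ke_j}$, and the exponents $k$ add up to $\sum_{k\ge1}\dim W^k$. Since $|z-z'|\le2e^{-\lambda(z,z')}\langle z\rangle\langle z'\rangle$, each such $f$ satisfies
$$-\log\|f(x)\|_\sigma\ge k\,\lambda(\sigma x_i,\sigma x_j)-O(1).$$
Lemma 5 now gives, for almost all terms,
$$\operatorname{Av}_\sigma b_{\sigma,N}\,\lambda(\sigma x_{i_\sigma},\sigma x_{j_\sigma})\le(1+\varepsilon/2)N\sum_iw_ih(x_i)+O(1).$$
As $b_{\sigma,N}/N\to b(w_{i_\sigma},w_{j_\sigma})$, this is a contradiction once $N$ is fixed large enough. ∎

*Proof of Theorem 1.* We may enlarge $E$ to a Galois extension. There are only finitely many possibilities for the degrees of α and β.

If α and β are conjugate, let $x$ list the conjugates of α, each with weight 1. Every $\sigma x$ contains both α and β, and $\sum h(x_i)=\log M(\alpha)$. Proposition 6 gives
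$$\tfrac13\lambda(\alpha,\beta)\le(1+\varepsilon)\log M(\alpha)+O(1).$$

In general, let $x$ list the conjugates of α with weight 1, followed by those of β with weight $w=\mu/(3\mu-6)\ge1$. Every $\sigma x$ has α in its first part and β in its second. Since $b(1,w)=1/\mu$, we get
$$\mu^{-1}\lambda(\alpha,\beta)\le(1+\varepsilon)\big(\log M(\alpha)+w\log M(\beta)\big)+O(1).$$
After renaming ε this is (2). The symmetric inequality is the case $\mu=3$. ∎

## 4. Clusters in any field: proof of Theorem 2(a)

Let $E$ be the normal closure of $K$. The group $G$ acts on indices by $\sigma\alpha^{(i)}=\alpha^{(\sigma i)}$. For a generator α of $K$, put
$$\lambda_{ij}=\lambda(\alpha^{(i)},\alpha^{(j)}),\qquad\Lambda=\sum_{\{i,j\}\subset\Sigma}\lambda_{ij}.$$
The product in (1) is at least $e^{-\Lambda}$.

**Upper bound.** For $I\subset\{1,\dots,r\}$, Proposition 6 applied to $(\alpha^{(i)})_{i\in I}$ gives
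$$\operatorname{Av}_\sigma\max_{\{i,j\}\subset\sigma I}\lambda_{ij}\le(3+\varepsilon)\frac{|I|}r\log M(\alpha)+O(1).\tag{4}$$
Choose $I$ at random, including each index independently with probability $2/s$. Each $\sigma I$ has the same distribution as $I$. The probability that $|I\cap\Sigma|\le1$ is
$$(1-2/s)^{s-1}(3-2/s)\le3e^{-2}<\tfrac12.$$
Given $|I\cap\Sigma|\ge2$, a uniformly random pair in $I\cap\Sigma$ is a uniformly random pair in Σ. So the expectation of the left side of (4) is at least $\frac12\Lambda/\binom s2$. The expectation of $|I|/r$ is $2/s$. Hence
$$\Lambda\le(6+2\varepsilon)(s-1)\log M(\alpha)+O(1).$$

**Lower bound.** Let $\Sigma'=\Sigma\cup\bar\Sigma$. The ring $O_K$ is a lattice in $K\otimes\mathbb R\subset\mathbb C^r$. Let $R$ be its covering radius in the maximum norm. Fix $z\in K\otimes\mathbb R$ whose coordinates are more than $2R$ apart.

For large $T$, choose $\beta\in O_K$ within distance $R$ of $z+T\mathbf 1_{\Sigma'}$. Its $r$ images are distinct, so $\alpha=1/\beta$ generates $K$. Moreover
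$$M(\alpha)=M(\beta)\asymp T^{|\Sigma'|},\qquad|\alpha^{(i)}-\alpha^{(j)}|\ll T^{-2}\quad(i,j\in\Sigma).$$
Thus $\kappa(\Sigma)\ge s(s-1)/|\Sigma'|=\rho(1-1/s)\ge\rho-1$. ∎

## 5. The asymptotic formula: proof of Theorem 2(b)

Let $z\in\mathbb C^r$ have distinct coordinates. For $t>0$, join $i$ and $j$ by an edge if $\lambda(z_i,z_j)>t$. A *cluster* of $z$ is a set $C$ with $|C|\ge2$ that is a connected component of this graph for some $t$. Let $\ell_C$ be the measure of the set of such $t$. Any two clusters are nested or disjoint.

For a set $C$ of indices, let $J_C$ be the ideal generated by the $X_i-X_j$ with $i,j\in C$.

**Lemma 7.** *Suppose that $f$ has degree at most $N$ in each variable, and that $f\in J_C^{k_C}$ for every cluster $C$ of $z$. Then*
$$|f(z)|\ll_{f,N}\exp\Big(-\sum_Ck_C\ell_C\Big)\prod_i\langle z_i\rangle^N.$$

*Proof.* Run through the pairs with $\lambda>0$ in decreasing order of λ, keeping a pair whenever it creates no cycle. This produces a forest. For each $t$, its edges with $\lambda>t$ have the same components as the graph above. So the forest edges inside a cluster $C$ form a spanning tree of $C$, and each forest edge $e=\{i,j\}$ satisfies $\lambda(z_i,z_j)=\sum_{C\supset e}\ell_C$.

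Use as coordinates the differences $Y_e$ along the forest edges, together with one variable $X_i$ from each tree (isolated vertices included). Then $J_C=(Y_e:e\subset C)$. Every monomial of $f$ therefore has degree at least $k_C$ in the $Y_e$ with $e\subset C$. So its $Y$-part has absolute value at most $\exp(-\sum k_C\ell_C)$ at $z$.

The degree of $f$ in the variable chosen from a tree with $m$ vertices is at most $Nm$. Within a tree $|z_i-z_j|<r$, so $\langle z_i\rangle\asymp\langle z_j\rangle$. There are finitely many forests, and the lemma follows. ∎

**Proposition 8.** *Assume that $G$ is transitive on unordered pairs of indices, and let $\varepsilon>0$. For all generators α of $K$, the clusters of $x=(\alpha^{(1)},\dots,\alpha^{(r)})$ satisfy*
$$\sum_C\ell_C\big(|C|-\sqrt{|C|}\big)\le(2+\varepsilon)\log M(\alpha)+O(1).$$

*Proof.* Suppose not. Take a generic sequence of points $x$, all with the same family $\mathcal C$ of clusters, along which the left side minus $(2+\varepsilon)\log M(\alpha)$ tends to $+\infty$. The clusters of $\sigma x$ are the sets $\sigma^{-1}C$, with the same lengths $\ell_C$.

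*Step 1: Casimir operators.* Put $N=2(r-1)$ and $V=V_{(N,\dots,N)}$. The operators
$$\mathsf e_i=\partial_i,\qquad \mathsf h_i=N-2X_i\partial_i,\qquad \mathsf f_i=NX_i-X_i^2\partial_i$$
give $r$ commuting actions of $\mathfrak{sl}_2$ on $V$. Write $\mathsf e_C=\sum_{i\in C}\mathsf e_i$, define $\mathsf h_C$ and $\mathsf f_C$ likewise, and put
$$\Omega_C=\mathsf h_C^2+2\mathsf e_C\mathsf f_C+2\mathsf f_C\mathsf e_C.$$
This operator acts by $m(m+2)$ on the components of highest weight $m$ for the action indexed by $C$. It commutes with $\Omega_{C'}$ when $C$ and $C'$ are nested or disjoint.

Give $V\otimes_E\mathbb C$ the Hermitian product in which the monomials $\prod X_i^{n_i}$ are orthogonal, with squared norms $\prod\binom N{n_i}^{-1}$. Then $\mathsf e_i^*=\mathsf f_i$ and $\mathsf h_i^*=\mathsf h_i$, so every $\Omega_C$ is self-adjoint.

We claim that
$$\Omega_Cf=m(m+2)f,\quad m=N|C|-2k\ge 0\quad\Longrightarrow\quad f\in J_C^k.\tag{5}$$
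A highest weight vector of weight $m$ is killed by $\sum_{i\in C}\partial_i$ and is homogeneous of degree $k$ in $(X_i)_{i\in C}$. It therefore lies in $J_C^k$. The lowering operator $\mathsf f_C$ preserves $J_C^k$, because its derivation part sends $X_i-X_j$ to $-(X_i^2-X_j^2)$. This proves (5).

*Step 2: averaging over $G$.* Let $U=\ker\Omega_{\{1,\dots,r\}}$ be the space of invariants. Every $\Omega_C$ preserves $U$. Expanding the definition, with $c=|C|$, gives
$$\Omega_C=cN(N+2)+\sum_{\{i,j\}\subset C}\omega_{ij},\qquad\omega_{ij}=2\mathsf h_i\mathsf h_j+4\mathsf e_i\mathsf f_j+4\mathsf f_i\mathsf e_j.$$
On $U$, the sum of all the $\omega_{ij}$ is $-rN(N+2)$. By transitivity on pairs, $\operatorname{Av}_\sigma\Omega_{\sigma^{-1}C}$ acts on $U$ as the scalar
$$N(N+2)\frac{c(r-c)}{r-1}=cN^2\,\frac{r(r-c)}{(r-1)^2}\le cN^2\qquad(c\ge2).\tag{6}$$

*Step 3: random bases.* Let $W$ be the image of $U$ modulo $\mathfrak p$, and let $d=\dim W$. The polynomial $\prod_{i<j}(X_i-X_j)^2$ lies in $U$ but not in $\mathfrak p$, so $d\ge1$. Let Π be the orthogonal projection of $U\otimes_E\mathbb C$ onto the orthogonal complement of $U\cap\mathfrak p$. It has rank $d$.

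Fix σ. Choose an orthogonal basis $(u_b)$ of $U$, with rational coefficients, consisting of common eigenvectors of the $\Omega_{\sigma^{-1}C}$ for $C\in\mathcal C$. This is possible because these operators commute, are rational and self-adjoint, and have integer eigenvalues. Let $m_b(C)=N|C|-2k_b(C)$ be the corresponding highest weights. By (5) and Lemma 7,
$$-\log\|u_b(x)\|_\sigma\ge\sum_Ck_b(C)\ell_C-O(1).\tag{7}$$

In the normalised basis write $\Pi=A^*A$, where $A$ has $d$ rows and $AA^*=1$. By the Cauchy–Binet formula,
$$\det\big(A\operatorname{diag}(t_b)A^*\big)=\sum_{|B|=d}|\det A_B|^2\prod_{b\in B}t_b.$$
Evaluate and differentiate this at $t=(1,\dots,1)$. We find that $|\det A_B|^2$ is a probability distribution on the sets $B$, and that $b\in B$ with probability $\Pi_{bb}$. If $B$ has positive probability, then $(u_b)_{b\in B}$ represents a basis of $W$.

Choose such a random set $B_\sigma$ for each σ. Then choose $\sigma\in G$ and $b\in B_\sigma$ uniformly. By (6),
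$$\mathbf E\big[m_b(C)(m_b(C)+2)\big]=\frac1d\operatorname{Av}_\sigma\operatorname{tr}\big(\Pi\,\Omega_{\sigma^{-1}C}\big)\le|C|N^2.$$
By the Cauchy–Schwarz inequality, $\mathbf E[m_b(C)]\le N\sqrt{|C|}$. Equivalently,
$$\mathbf E[k_b(C)]\ge\tfrac N2\big(|C|-\sqrt{|C|}\big).$$

Apply Lemma 5 to each of the finitely many possible families $(B_\sigma)$, use (7), and take expectations. For almost all terms this gives
$$\frac N2\sum_C\ell_C\big(|C|-\sqrt{|C|}\big)\le(1+\varepsilon/2)N\log M(\alpha)+O(1),$$
a contradiction. ∎

*Proof of Theorem 2(b).* The lower bound was proved in §4. For a cluster $C$ put $c=|C|$, $a_C=|C\cap\Sigma|$ and $\rho_C=a_C^2/c$. If $\lambda_{ij}>t$, then $i$ and $j$ lie in one component at level $t$. Hence $\Lambda\le\sum_C\ell_C\binom{a_C}2$. Since $a_C\le c$,
$$a_C(a_C-1)\le\frac{a_C^2}{c^2}(c+\sqrt c)(c-\sqrt c)\le(\rho_C+\sqrt{\rho_C})(c-\sqrt c).$$

Every nonempty set $D=\bar D$ satisfies $|D\cap\Sigma|^2/|D|\le\rho$. To see this, put $u=|D\cap\Sigma\cap\bar\Sigma|$ and $v=|(D\cap\Sigma)\setminus\bar\Sigma|$. Then $|D|\ge u+2v$. The function $(u+v)^2/(u+2v)$ is non-decreasing in both variables, and it equals ρ when $u$ and $v$ take their largest values.

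Complex conjugation permutes the clusters and preserves their lengths, and $C,\bar C$ are equal or disjoint. Taking $D=C\cup\bar C$ gives $(\rho_C+\rho_{\bar C})/2\le\rho$ in both cases. By concavity of the square root,
$$\Lambda\le\tfrac12(\rho+\sqrt\rho)\sum_C\ell_C\big(|C|-\sqrt{|C|}\big).$$
Proposition 8 completes the proof. ∎

## 6. Varying fields: proof of Theorem 3

Call $f\in\mathbb Q(z)$ *reciprocal* if $f(1/z)=1/f(z)$. If a function $x$ has a zero of order 2 at $0$, there is a local holomorphic involution $\iota(z)=-z+O(z^2)$ with $x\circ\iota=x$.

**Lemma 9.** *For every $r\ge2$ there are reciprocal functions $x$ and $t$, of degrees $3$ and $r$, each with a zero of order exactly 2 at $0$, such that $t-t\circ\iota$ vanishes to order exactly $2r-1$ at $0$.*

*Proof.* For a small rational $a>0$ put
$$x=z^2\frac{z-a}{1-az}.$$
Run the following form of Schur's algorithm:
$$f_0=z,\qquad\gamma_n=f_n(a),\qquad g_n=\frac{f_n-\gamma_n}{1-\gamma_nf_n},\qquad f_{n+1}=\frac x{g_n}.$$

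Suppose for now that $0<\gamma_n<1$ for all $n<r$. If $f_n$ is reciprocal and vanishes at 0, then $g_n$ is reciprocal of the same degree. It vanishes at $a$, has a pole at $1/a$, and is finite and nonzero at $0$ and $\infty$. So $f_{n+1}$ is reciprocal, and its divisor of zeros is
$$2[0]+(\text{polar divisor of }g_n)-[1/a].$$
Thus $\deg f_n=n+1$, and $f_n$ has a double zero at 0 for $n\ge1$. Also
$$f_{n+1}-f_{n+1}\circ\iota=x\cdot\Big(\frac1{g_n}-\frac1{g_n\circ\iota}\Big),$$
so the order of $f_n-f_n\circ\iota$ at 0 increases by exactly 2 at each step. It equals $2n+1$, and $t=f_{r-1}$ is as required.

It remains to arrange $0<\gamma_n<1$. We first study the limit $a\to0$. Put $X=w^2(w-1)$, a local coordinate at $w=1$. Lagrange inversion gives
$$\frac1w=\sum_{k\ge0}\mu_k(-X)^k,\qquad\mu_k=\frac1{2k+1}\binom{3k}k=\Big(\frac{27}4\Big)^k\frac{(1/3)_k}{(1)_k}\cdot\frac{(2/3)_k}{(3/2)_k},$$
where $(u)_k$ is the rising factorial. For $0<u<v$, the numbers $(u)_k/(v)_k$ are the moments of a beta distribution. So $(\mu_k)$ is the moment sequence of a positive measure on $[0,27/4]$ with infinite support.

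Stieltjes [20] proved that the series attached to such a measure has a continued fraction expansion with positive coefficients. In our notation,
$$w=c_0+\cfrac X{c_1+\cfrac X{c_2+\cdots}}\qquad\text{with all }c_n>0.$$
Equivalently, the functions $F_0=w$ and $F_{n+1}=X/(F_n-F_n(1))$ are regular at $w=1$, with $F_n(1)=c_n$ and $F_n'(1)=1/c_{n+1}\neq0$.

Now regard $a$ as a variable. Let $\delta_n=1$ for even $n$ and $\delta_n=2$ for odd $n$, and put $\Phi_n(a,w)=a^{-\delta_n}f_n(aw)$. The recursion becomes $\Phi_0=w$ and
$$\Phi_{n+1}(a,w)=\frac{w^2\big(1-a^{2\delta_n}\Phi_n(a,1)\Phi_n(a,w)\big)}{1-a^2w}\cdot\frac{w-1}{\Phi_n(a,w)-\Phi_n(a,1)}.$$
Since $F_n'(1)\ne0$, induction shows that $\Phi_n$ is holomorphic near $(0,1)$ and that $\Phi_n(0,w)=F_n(w)$. Hence $\gamma_n=a^{\delta_n}(c_n+O(a))$. For small rational $a>0$ this lies in $(0,1)$ for all $n<r$. ∎

*Proof of Theorem 3.* Let $\psi(z)=\sqrt2\,(1+z)/(1-z)$, and put $\hat x=\psi\circ x\circ\psi^{-1}$ and $\hat t=\psi\circ t\circ\psi^{-1}$. The automorphism $\sqrt2\mapsto-\sqrt2$ turns $\psi(z)$ into $\psi(1/z)$. Since $x$ and $t$ are reciprocal, $\hat x$ and $\hat t$ are defined over $\mathbb Q$.

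We have $t\notin\mathbb C(x)$ because $t\ne t\circ\iota$. As $[\mathbb C(z):\mathbb C(x)]=3$ is prime, $(\hat x,\hat t)$ maps $\mathbb P^1$ birationally onto a curve $P(X,T)=0$. Here $P\in\mathbb Z[X,T]$ is absolutely irreducible, with $\deg_XP=r$ and $\deg_TP=3$.

Near $\psi(0)=\sqrt2$ choose a local coordinate $y$ with $\hat x=\sqrt2+y^2$. The involution becomes $y\mapsto-y$. By Lemma 9,
$$\hat t=\sqrt2+\phi(y^2)+O(y^{2r-1}),$$
where φ is holomorphic, $\phi(0)=0$ and $\phi'(0)\ne0$.

For $T\ne\sqrt2$ close to $\sqrt2$, the equation $\hat t=T$ has two distinct solutions $y_1,y_2=O(|T-\sqrt2|^{1/2})$. We have $y_1\ne-y_2$, because $\hat t(y)\ne\hat t(-y)$ for small $y\neq0$. So $\sqrt2+y_1^2$ and $\sqrt2+y_2^2$ are distinct roots of $P(X,T)$, at distance
$$|y_1^2-y_2^2|\ll|\phi(y_1^2)-\phi(y_2^2)|\ll|T-\sqrt2|^{r-1/2}.\tag{8}$$

The rational $T$ for which $P(X,T)$ fails to be irreducible of degree $r$ form a thin set. By Hilbert's irreducibility theorem in the form of [19, §3.5], a thin subset of $\mathbb Q$ is not dense in $\prod_{\ell\in S}\mathbb Q_\ell$ for a suitable finite set $S$ of primes. So there are positive integers $p_0,q_0,m$ such that $P(X,p/q)$ is irreducible of degree $r$ whenever $p,q$ are positive integers with $(p,q)\equiv(p_0,q_0)\pmod m$.

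Choose a unit $u>1$ of $\mathbb Z[\sqrt2]$ with $u\equiv1\pmod m$. Define $p+q\sqrt2=(p_0+q_0\sqrt2)u^n$ and let $n\to\infty$. Then $|p/q-\sqrt2|\asymp q^{-2}$. A root α of $q^3P(X,p/q)\in\mathbb Z[X]$ has degree $r$ and $M(\alpha)\ll q^3$. By (8), two of its conjugates are at distance $\ll q^{-(2r-1)}$. ∎

## 7. Degree four: proof of Theorem 4

### 7.1 Quartics with two close pairs

Put $\eta=\sqrt2-1$ and $\tau=\eta^m$, with $m$ odd and large. Define $A,B\in\mathbb Z[y]$ by $A+B\sqrt2=\tau^{-1}(y^2-\eta)$, and set
$$P_m(y)=2A\,(B+2y)+y^4+1.$$
For example, $P_3=71y^4+28y^3-58y^2-12y+13$. The coefficients of $P_m$ are $O(\tau^{-2})$.

We have $P_m\equiv(y+1)^4\pmod 2$. Since $\sqrt2$ divides $1-\eta$, the integer $A(1)$ is even, so $P_m(1)\equiv2\pmod4$. By Eisenstein's criterion applied to $P_m(y+1)$, the polynomial $P_m$ is an irreducible quartic.

Write $Y=y^2-\eta$ and $k=2\sqrt2$. Then $A-B\sqrt2=-\tau(Y+k)$ and $y^4+1=Y^2+2\eta Y+k\eta$. Therefore
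$$k\tau^2P_m=Y^2+2k\tau yY+k\tau^2(Y^2+2\eta Y+k\eta)-2k\tau^3y(Y+k)-\tau^4(Y+k)^2.$$
Using $y^2=Y+\eta$ and $k=2\eta+2$, this equals $S^2+R$, where
$$S=Y+k\tau y-k\tau^2,\qquad R=k\tau^2Y^2-2k\tau^3yY-\tau^4\big((Y+k)^2+k^2\big).$$
The zeros of $S$ are $\xi_\pm=-\sqrt2\,\tau\pm\sqrt{\eta+(k+2)\tau^2}$.

On the discs $|y-\xi_\pm|\le\tau^2$ we have $Y=-k\tau y+O(\tau^2)$ and $y^2=\eta+O(\tau)$. Since $(k+2)\eta=2$, on these discs
$$R=k^2\tau^4\big((k+2)\eta-2\big)+O(\tau^5)=O(\tau^5).$$
By Rouché's theorem, $P_m$ has two roots $\beta_1,\beta_2=\xi_++O(\tau^{5/2})$ and two roots $\beta_3,\beta_4=\xi_-+O(\tau^{5/2})$.

### 7.2 Transferring the closeness to one pair

Put $Q=\tau^{-5/4}$. Let $\xi=\xi_0+\xi_1\tau+\xi_2\tau^2$ be the Taylor polynomial of order 2 of $\xi_+$. Its coefficients are fixed real algebraic numbers. Note that $\xi_0=\sqrt\eta\notin\mathbb Q(\sqrt2)$, because η has a negative conjugate. The next argument follows Corvaja and Zannier's method for power sums [7].

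**Lemma 10.** *Let $0<\varepsilon<1$. For large odd $m$ there is no nonzero $(p,q)\in\mathbb Z^2$ with $|q|\le Q^{1-\varepsilon}$ and $|p-q\xi|\le Q^{-1-\varepsilon}$.*

*Proof.* Suppose that there are solutions for infinitely many $m$. Then $q\ne0$ and $p/q\to\sqrt\eta$. Fix $n$ with $\varepsilon(2n-1)>3$. Write $\tau^j=a_j+b_j\sqrt2$, so that $\tau^{-j}=(-1)^j(a_j-b_j\sqrt2)$. Consider
$$v=\big(p,\ q,\ (pa_j,pb_j,qa_j,qb_j)_{1\le j\le n}\big)\in\mathbb Z^{4n+2}.$$
It satisfies $\|v\|\ll Q^{n+1}$.

The numbers $p\tau^j$ and $q\tau^j$, for $|j|\le n$, are the values at $v$ of $4n+2$ fixed independent linear forms over $\mathbb Q(\sqrt2)$. For $-n\le j\le n-2$, replace $p\tau^j$ by
$$(p-q\xi)\tau^j=p\tau^j-\xi_0q\tau^j-\xi_1q\tau^{j+1}-\xi_2q\tau^{j+2}.$$
The forms remain independent and have fixed algebraic coefficients. The absolute value of their product at $v$ is
$$|q|^{2n+1}|p|^2|p-q\xi|^{2n-1}\ll Q^{4-2\varepsilon(2n-1)}\le Q^{-2}.$$

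Schmidt's Subspace Theorem [17] says that the integer vectors for which such a product is at most $\|v\|^{-\delta}$, with $\delta>0$ fixed, lie in finitely many proper rational subspaces. So for infinitely many $m$ we have $pC_1(\tau)=qC_2(\tau)$, where $C_1,C_2$ are fixed Laurent polynomials over $\mathbb Q(\sqrt2)$, not both zero.

Since $q\neq0$, we have $C_1\ne0$. Hence $p/q=C_2(\tau)/C_1(\tau)$ tends to a point of $\mathbb Q(\sqrt2)\cup\{\infty\}$. This contradicts $p/q\to\sqrt\eta$. ∎

The convex body $|q|\le Q$, $|p-q\xi|\le Q^{-1}$ has area 4. By Lemma 10 its first minimum is at least $Q^{-\varepsilon}$. By Minkowski's theorem its second minimum is at most $Q^\varepsilon$. So $\mathbb Z^2$ has a basis $(p,q),(p',q')$ with
$$|q|\le|q'|\le Q^{1+\varepsilon},\qquad|p-q\xi|,\ |p'-q'\xi|\le Q^{-1+\varepsilon}.$$
Since the determinant is $\pm1$, we also have $|q'|\ge\frac12Q^{1-\varepsilon}$.

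The numbers $\alpha_i=(q\beta_i-p)/(q'\beta_i-p')$ are the conjugates of a quartic number α. Put $\varphi_i=\max(|q\beta_i-p|,|q'\beta_i-p'|)$.

* For $i=1,2$ we have $\beta_i=\xi+O(Q^{-2})$, so $\varphi_i\ll Q^{-1+\varepsilon}$.
* For $i=3,4$ we have $|\beta_i-\xi|\asymp1$, so $\varphi_i\asymp|q'\beta_i-p'|\asymp|q'|$.

The measure $M(\alpha)$ equals $\prod\varphi_i$ times the leading coefficient of the minimal polynomial of $\beta_1$ (see [12, §2]). Hence
$$M(\alpha)\ll\tau^{-2}Q^{4\varepsilon}=Q^{8/5+4\varepsilon},\qquad|\alpha_3-\alpha_4|=\frac{|\beta_3-\beta_4|}{|q'\beta_3-p'|\,|q'\beta_4-p'|}\ll Q^{-4+2\varepsilon}.$$
Letting $m\to\infty$ and then $\varepsilon\to0$ gives $\kappa(4)\ge5/2$.

### 7.3 The conditional upper bound

The link with Hall's conjecture parallels the treatment of monic cubics by Bugeaud and Mignotte [5]. Let $a_0\prod_{i=1}^4(X-\alpha_i)$ be the minimal polynomial of a quartic number, with measure $M$ and discriminant $D\neq0$. Put
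$$u_1=a_0(\alpha_1-\alpha_2)(\alpha_3-\alpha_4),\quad u_2=a_0(\alpha_1-\alpha_3)(\alpha_4-\alpha_2),\quad u_3=a_0(\alpha_1-\alpha_4)(\alpha_2-\alpha_3).$$
Then $u_1+u_2+u_3=0$ and $(u_1u_2u_3)^2=D$. The classical integer invariants $I,J$ of the quartic satisfy $2I=\sum u_i^2$ and $27D=4I^3-J^2$ (see [6]).

The $u_i$ are therefore the roots of $Z^3-IZ\pm\sqrt D$. So $L=\max|u_i|$ satisfies $L\ll\max(|I|^{1/2},|D|^{1/6})$. Hall's conjecture applied to $(4I)^3-(4J)^2=432D$ now gives
$$L^{1-2\varepsilon}\ll|D|\le|u_1|^2L^4.$$
Thus $|u_1|\gg L^{-3/2-\varepsilon}$. Since $L\le4M$ and $|u_1|\le2M|\alpha_1-\alpha_2|$, we obtain $|\alpha_1-\alpha_2|\gg M^{-5/2-\varepsilon}$. ∎
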